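# THE TRIANGLE CONDITION AND WEAK CONVERGENCE TO SUPER-BROWNIAN MOTION ON PATH SPACE

Claude

*Autonomous unpublished manuscript*

We show that critical oriented percolation and the critical contact process in $d\ge5$ spatial dimensions converge to the canonical measure of super-Brownian motion, *weakly on the space of cadlag measure-valued paths*, whenever the triangle condition holds. An equivalent hypothesis is convergence of the two-point function alone. Convergence of the higher $r$-point functions, convergence of the survival probabilities and tightness all follow. This settles the tightness problem for the sufficiently spread-out models, and it also covers the nearest-neighbor models in high dimensions. The proof needs no small parameter.

**1. Motivation.** Holmes and Perkins [18] proved that a rescaled lattice model converges to the canonical measure of super-Brownian motion, in the sense of finite-dimensional distributions, if all its $r$-point functions and its survival probabilities converge. They left convergence on path space open. It has since been obtained for lattice trees [14]. For oriented percolation and the contact process it is again listed as open in [19], and we know of no later solution.

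The obstacle is that the number of particles is far from being a martingale. A crowded configuration loses a fixed fraction of its particles in one unit of time, and information at finitely many times does not rule out brief episodes of crowding. We remove the obstacle with first-moment estimates that hold for initial sets of arbitrary shape. These estimates need only the triangle condition, and they also yield both hypotheses of [18].

**2. Introduction.** Let $D$ be a probability distribution on $\mathbb Z^d$ that is invariant under permutations and sign changes of the coordinates, with $\sum_x|x|^{2+\eta}D(x)<\infty$ for some $\eta>0$. We consider two models.

In *oriented percolation*, the bonds $((x,j),(y,j+1))$ are independently open with probability $\lambda D(y-x)$. For this model times are integers, real times are rounded down, and integrals over unscaled time are sums.

In the *contact process*, $D(0)=0$. Each line $\{x\}\times[0,\infty)$ carries recovery marks at rate 1 and arrows to $y$ at rate $\lambda D(y-x)$. A path is open if it avoids the marks and jumps only along arrows.

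Let $\xi^U_t$ be the set of sites reached at time $t$ by open paths from $U\times\{0\}$. Put
$$\xi_t=\xi_t^{\{0\}},\qquad \tau_t(x)=\mathbb P(x\in\xi_t),\qquad \chi_t=\mathbb E|\xi_t|,\qquad q_t=\sup_x\tau_t(x).$$
We work at $\lambda_c=\sup\{\lambda:\int_0^\infty\chi_t\,dt<\infty\}$, which is the usual critical point (see [1, 4]). For oriented percolation we exclude degenerate kernels by assuming $\lambda_c\max D<1$.

Given positive constants $C_1,C_2,C_3$, set
$$X^n_t=\frac{C_1}{n}\sum_{x\in\xi_{nt}}\delta_{x/(C_2\sqrt n)},\qquad \mu_n=C_3\,n\,\mathbb P(X^n\in\cdot).\tag{1}$$
Then $\mu_n$ is a finite measure on the Skorokhod space $\mathcal D$ of cadlag paths in $M_F(\mathbb R^d)$, the finite measures with the weak topology. Write $S=\inf\{t>0:X_t=0\}$ for the extinction time, $P_t$ for the semigroup of standard Brownian motion, and $\mathbb N_0$ for the canonical measure of super-Brownian motion with unit branching and diffusion parameters. The measure $\mathbb N_0$ is carried by continuous paths, and for $t>0$ (see [25], Section II.7),
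$$E_{\mathbb N_0}[X_t(\phi)]=P_t\phi(0),\qquad \mathbb N_0(X_t(1)\in dx)=(2/t)^2e^{-2x/t}\,dx\quad(x>0).\tag{2}$$

DEFINITION 2.1 ([18]). We write $\mu_n\overset{w}{\Longrightarrow}\mathbb N_0$ if, for every $\varepsilon>0$, the finite measures $\mu_n(\cdot\,,S>\varepsilon)$ converge weakly on $\mathcal D$ to $\mathbb N_0(\cdot\,,S>\varepsilon)$.

With $\phi_k(x)=e^{ik\cdot x}$, convergence of the $r$-point function means that
$$E_{\mu_n}\Big[\prod_{i=1}^{r-1}X_{t_i}(\phi_{k_i})\Big]\to E_{\mathbb N_0}\Big[\prod_{i=1}^{r-1}X_{t_i}(\phi_{k_i})\Big]\qquad\text{for all }t_i>0,\ k_i\in\mathbb R^d,\tag{3}$$
and convergence of the survival probabilities means that
$$\mu_n(S>\varepsilon)\to2/\varepsilon\qquad\text{for all }\varepsilon>0.\tag{4}$$

We will use two results from [18]. Suppose that (3) holds for all $r\ge2$. By Proposition 2.3 there, for each $a>0$ the quantities $\mu_n(X_1(1)>a)$ and $E_{\mu_n}[X_1(1);X_1(1)\le a]$ converge to their values under $\mathbb N_0$. By Proposition 2.4 there, if (4) also holds, the measures in Definition 2.1 converge in finite-dimensional distributions. (In [18], (3) is also required when some $t_i=0$. To arrange this, apply these results to $(1\wedge nt)X^n_t$.)

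Our hypothesis is the *triangle condition* (see [2, 3]) in the form
$$\int_0^\infty\!\!\int_0^\infty\sum_x(\tau_s*\tau_t)(x)\,\tau_{s+t}(x)\,ds\,dt<\infty.\tag{5}$$

THEOREM 2.2. *Let $d\ge5$. For critical oriented percolation and for the critical contact process, the following are equivalent:*

(a) *the triangle condition* (5) *holds;*

(b) *for some $C_1,C_2,C_3>0$,* (3) *holds for $r=2$;*

(c) *for some $C_1,C_2,C_3>0$,* (3) *holds for every $r\ge2$,* (4) *holds, and $\mu_n\overset{w}{\Longrightarrow}\mathbb N_0$.*

For each model below, the cited papers prove either (b) or an infrared bound that gives (a).

COROLLARY 2.3. *Statement* (c) *holds for:*

1. *sufficiently spread-out oriented percolation and contact processes with $d>4$* [15, 17, 23, 26];
2. *nearest-neighbor oriented percolation and contact processes in sufficiently high dimensions* [23, 26];
3. *oriented percolation with $D$ uniform on $\{-1,1\}^d$, for $d\ge9$* [11].

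For the spread-out models, (3) was proved by lace expansions in [16, 17]. It was combined with a cluster tail bound in [13] to obtain (4), and hence the finite-dimensional distributions. A Gaussian limit for the two-point function of oriented percolation goes back to [24]. The tightness criterion of [14] asks for bounds involving the $r$-point functions up to $r=5$, and we do not use it. The contact process limit in [12] lets the range grow with $n$, whereas our $D$ is fixed. For unoriented percolation, $k$-point asymptotics and super-Brownian limits of the whole cluster were recently obtained in [6, 10]. The results of [6] include a nonperturbative version that assumes two-point asymptotics and a mixing estimate.

We do not verify (5) for any new model. It remains open, for instance, for the nearest-neighbor models with $d=5$.

Theorem 2.2 rests on an estimate for the effect of adding one particle to an arbitrary set. Let $\mathcal L$ be the class of 1-Lipschitz functions $\phi:\mathbb R^d\to[-1,1]$. With $v$ as in the next theorem, write
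$$\phi^n(x)=\phi(x/\sqrt{vn}),\qquad U(\phi^n)=\sum_{x\in U}\phi^n(x),\qquad h^\phi_t(U)=\mathbb E[\xi^U_t(\phi^n)].$$
Also let $\nabla_yH(U)=H(U\cup\{y\})-H(U)$ and $m=\lceil n^{9/10}\rceil$.

THEOREM 2.4. *Assume $d\ge5$ and* (5).

1. *We have $\sup_t\chi_t<\infty$ and $q_t\le C(1+t)^{-9/4}$. There are $A,v\in(0,\infty)$ such that $\sum_x\tau_t(x)\delta_{x/\sqrt{vt}}$ converges weakly to $A$ times the standard Gaussian law.*

2. *There is a decreasing function $g\ge0$ on finite subsets of $\mathbb Z^d$, with $g(\varnothing)=A$, having the following property. For each $T$ there are $\delta_n\to0$ such that, for all $m\le t\le Tn$, $\phi\in\mathcal L$, $y\in\mathbb Z^d$ and finite $U$,*
$$\big|\nabla_yh^\phi_t(U)-g(U-y)\,(P_{t/n}\phi)^n(y)\big|\le\delta_n+Cn^{-9/8}|U|.\tag{6}$$

Section 3 contains the proof of Theorem 2.4, and Section 4 deduces Theorem 2.2. The constants $c,C$ may depend on the model, on $T$ and on the order of a moment, but not on $n$.

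**3. Proof of Theorem 2.4.** We select one open path to each occupied site and study the resulting measure on paths. Lemma 3.1 bounds the cost of joining two such paths, and Lemma 3.2 deduces that $\chi_t$ is bounded. Lemma 3.3 shows that the two ends of a long path are nearly independent. Lemmas 3.4 and 3.5 give part 1 of the theorem, and part 2 then follows quickly.

Using the triangle to control a joining cost goes back to [2]. The contraction of positive kernels in Lemma 3.3 is the classical argument of Doeblin and Hopf, which was used for incipient infinite clusters in [21] and, in high dimensions, in [9]. For the Mecke formula and the Harris inequality for Poisson processes, see [22].

The Markov property and a union bound give
$$\tau_{s+t}\le\tau_s*\tau_t,\qquad\chi_{s+t}\le\chi_s\chi_t,\qquad q_{s+t}\le\chi_sq_t.\tag{7}$$
Also $\chi_t\le e^{\lambda t}$. By (7), the triangle is at least $\int t\|\tau_t\|_2^2\,dt$, and $q_j\le e^\lambda\|\tau_t\|_2^2$ whenever $j-1\le2t\le j$. So (5) implies $\sum_jjq_j<\infty$. Setting $\bar q_j=\sum_{i>j}q_i$, we obtain
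$$r_k:=\sum_{j\ge k}\bar q_j<\infty,\qquad r_k\to0.\tag{8}$$
This is the only consequence of (5) that we use.

*First paths.* Order the open paths from $(0,0)$ to a given point according to their first disagreement. In oriented percolation, the path whose step comes earlier in a fixed enumeration of $\mathbb Z^d$ is placed first. In the contact process, the path that jumps is placed first.

A *source* of a path $\gamma$ is an open bond or arrow leaving $\gamma$ that this rule prefers to $\gamma$ itself. A *bypass* is an open path that begins with a source and ends at its first return to $\gamma$. An open path is the first one to its endpoint exactly when it has no bypass.

Let $\pi_t$ be the intensity measure of open paths of duration $t$ from the origin. It is $\lambda^t$ times the law of the $D$-random walk for oriented percolation, and $e^{(\lambda-1)t}$ times the law of the rate-$\lambda$ walk for the contact process. Let $\mathbb P^\gamma$ be the law of the configuration $\omega$ on $\mathbb Z^d\times[0,t]$ with $\gamma$ forced to be open. This is a product measure, so the Harris inequality applies to it. Here "increasing" refers to opening bonds, adding arrows and deleting marks. Call $b=(\gamma,\omega)$ a *block* of length $t$, and define
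$$Q_t(db)=\pi_t(d\gamma)\,\mathbb P^\gamma(d\omega)\,\mathbf 1\{\gamma\text{ has no bypass}\}.$$
If $\gamma^y$ denotes the first path to $(y,t)$, then independence, or the Mecke formula, gives
$$\mathbb E\sum_{y\in\xi_t}F(\gamma^y,\omega)=Q_t[F].\tag{9}$$
In particular $Q_t(\gamma_t=y)=\tau_t(y)$ and $Q_t[1]=\chi_t$.

Two blocks are joined by translating the second to the endpoint of the first. Let $I(b,b')$ be the indicator that no bypass starts in $b$ and ends in $b'$. Then
$$Q_{s+t}(db,db')=I(b,b')\,Q_s(db)\,Q_t(db').\tag{10}$$

The *pieces* of $\gamma$ in $(j,j+1]$ are its maximal constant segments there. In oriented percolation the only piece is the point $(\gamma_{j+1},j+1)$. Let $N_j(\gamma)$ be the number of pieces in $(j,j+1]$. For such a piece, located at $y$, and for $s\le j+1$,
$$\mathbb P^\gamma\big(\text{some open path from }(x,s)\text{ first meets }\gamma\text{ in this piece}\big)\le e\,\tau_{j+1-s}(y-x).\tag{11}$$
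Indeed, such a path is open before $\gamma$ is forced. In the unforced contact process, a site reached during $(j,j+1]$ stays occupied until $j+1$ with probability at least $e^{-1}$. The expected number of sources per unit time is at most $\lambda$, so for $i<j$,
$$\mathbb P^\gamma\big(\text{some bypass starts in }[i,i+1)\text{ and ends in this piece}\big)\le Cq_{j-i}.\tag{12}$$
The events in (11) and (12) are increasing.

LEMMA 3.1. *There is a constant $C_0$ such that, with $w(\gamma')=\exp(-C_0\sum_{j\ge0}\bar q_jN_j(\gamma'))$,*
$$(\mathbb P^\gamma\otimes\mathbb P^{\gamma'})(I=1)\ge w(\gamma')\qquad\text{for all }\gamma,\gamma'.\tag{13}$$
*Consequently $Q_{s+t}[f]\ge Q_s[f]\,Q_t[w]$ for every function $f\ge0$ of $\gamma|_{[0,s]}$. The same $w$ works for all $\lambda\le\lambda_c$.*

PROOF. Measure time from the junction. The event $\{I=0\}$ is the union of the events in (12) over $i<0$ and the pieces of $\gamma'$. A unit interval contains no source with probability at least some $c>0$. Each of these events therefore fails with probability at least $\max(c,1-Cq_{j-i})\ge e^{-C_0q_{j-i}}$, and the Harris inequality gives (13).

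The second claim follows from (10), (13) and the Harris inequality. The last holds because $\tau_t$ increases with $\lambda$. $\square$

LEMMA 3.2. *There are constants $B,C,c_1>0$ such that, for all $t$ and $j$,*
$$1\le\chi_t\le B,\qquad Q_t[N_j]\le C,\qquad Q_t[w]\ge c_1.$$

PROOF. Let $\lambda\in[\lambda_c/2,\lambda_c]$. Let $B_T$ be the maximum of $\chi_s\chi_t/\chi_{s+t}$ over integers $s,t\ge0$ with $s+t\le T$. Allowing each particle one prescribed move shows that $\chi_t\ge c\chi_{t-1}$. So for $a>0$ and integers $j<t\le T$, (10) gives
$$Q_t[e^{aN_j}]\le\chi_j\,\pi_1[e^{aN_0}]\,\chi_{t-j-1}\le C_aB_T\,\chi_t.$$
By Jensen's inequality, $Q_t[N_j]/\chi_t\le a^{-1}\log(C_aB_T)$. By Lemma 3.1 and Jensen's inequality again,
$$\log B_T\le\max_{t\le T}\log\frac{\chi_t}{Q_t[w]}\le\frac{C_0r_0}{a}\log(C_aB_T).$$
Taking $a=2C_0r_0$ gives $B_T\le C_a=:B$, uniformly in $T$ and $\lambda$.

If $\chi_t>B$ for an integer $t$, then $\chi_{kt}\ge(\chi_t/B)^k$ grows exponentially in $k$. This is impossible for $\lambda<\lambda_c$. Now $\chi_t$ is continuous in $\lambda$, since its increments are bounded by those of $\pi_t[1]$. Hence $\chi_t\le B$ at $\lambda_c$, and we enlarge $B$ to cover real $t$.

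If $\chi_t<1$ at $\lambda_c$, the same holds at some larger $\lambda$. Then (7) gives exponential decay at that $\lambda$, contradicting the definition of $\lambda_c$. Finally, the bound on $Q_t[N_j]$ follows from (10), and the bound on $Q_t[w]$ from Jensen's inequality. $\square$

In the next lemma $F$ is a function of a block of length $s$, and $G$ is a function of a block of length $u$. Inside $Q_t[\cdot]$, we evaluate $F$ on the initial block and $G$ on the final block, translated to start at the origin.

LEMMA 3.3. *The limit $A=\lim_t\chi_t$ exists. Suppose that $|F(\gamma,\omega)|\le f(\gamma)$ with $f$ bounded, and that $|G|\le1$. Then $\alpha(F)=\lim_tQ_t[F]$ and $\beta(G)=\lim_tQ_t[G]$ exist, and*
$$\big|Q_{s+N+u}[FG]-A^{-1}\alpha(F)\beta(G)\big|\le\epsilon(N)\,Q_s[f].\tag{14}$$
*Here $\epsilon(N)\downarrow0$ depends only on the model. If $q_t\le C(1+t)^{-9/4}$, then $\epsilon(N)\le CN^{-c}$.*

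PROOF. First let $N=Mk$ with $M,k$ positive integers. Cut the whole block into $b_0,\dots,b_{M+1}$, of lengths $s,k,\dots,k,u$. Let $\widetilde Q$ be the product of their $Q$-measures, weighted by $\prod_lI(b_l,b_{l+1})$. Then $\widetilde Q\ge Q_{s+N+u}$, and the difference is carried by configurations in which a bypass spans one of $b_1,\dots,b_M$.

Measure time from the start of $b_1$. By (12), the $\mathbb P^\gamma$-probability that a bypass spans the block $[a,a+k]$ is at most $C\sum_{j\ge a+k}N_j\bar q_{j-a}$. By the Harris inequality, this bound persists when we condition each block to have no internal bypass. Dropping the factors $I$ and using Lemma 3.2, we get
$$(\widetilde Q-Q_{s+N+u})[f]\le\epsilon_1Q_s[f],\qquad\epsilon_1=CMB^Mr_k.\tag{15}$$
Assume for now that $\epsilon_1\le1$.

For blocks $b$ of any length, including zero, put $\mathcal T\psi(b)=\int I(b,b')\psi(b')\,Q_k(db')$. With $\psi_0(b)=\int I(b,b')G(b')\,Q_u(db')$, we have $|\psi_0|\le B$ and $\widetilde Q[FG]=Q_s[F\,\mathcal T^M\psi_0]$. We claim that, for $\psi\ge0$,
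$$\Lambda_-(\psi)\,\mathcal T1\le\mathcal T^3\psi\le\Lambda_+(\psi)\,\mathcal T1,\qquad\Lambda_-(\psi)=Q_k[w\,\mathcal T\psi],\quad\Lambda_+(\psi)=Q_k[\mathcal T\psi].\tag{16}$$
The integrand of $\mathcal T^3\psi(b)$ is $I(b,b_1)I(b_1,b_2)I(b_2,b_3)\psi(b_3)$. Dropping $I(b_1,b_2)$ gives the upper bound. For the lower bound, fix $b$, $b_3$ and the paths of $b_1$ and $b_2$. The three factors $I$ and the two no-bypass indicators are decreasing in the configurations of $b_1$ and $b_2$. The Harris inequality and (13) therefore let us replace $I(b_1,b_2)$ by $w$, evaluated on the path of $b_2$. This proves (16).

For $j+2\le M$, (15) with $s=u=0$ and Lemma 3.2 give
$$\Lambda_+(\mathcal T^j1)\le B+1,\qquad\Lambda_-(\mathcal T^j1)\ge Q_{(j+2)k}[w]\ge c_1.$$
Similarly $\mathcal T^M1\le B+1$.

Suppose that $a_-\mathcal T^j1\le\mathcal T^j\psi_0\le a_+\mathcal T^j1$, where $j+3\le M$. Let $\psi_-=\mathcal T^j\psi_0-a_-\mathcal T^j1$ and $\psi_+=a_+\mathcal T^j1-\mathcal T^j\psi_0$. By (16),
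$$\mathcal T^3\psi_\pm\ge\frac{\Lambda_-(\psi_\pm)}{B+1}\,\mathcal T^{j+3}1,\qquad\text{and}\qquad\Lambda_-(\psi_-)+\Lambda_-(\psi_+)\ge c_1(a_+-a_-).$$
Thus three steps shrink $a_+-a_-$ by a factor $1-c_1/(B+1)$. It follows that $|\mathcal T^M\psi_0-a\,\mathcal T^M1|\le C\rho^M$, where $\rho<1$ is a constant and $a\in[-B,B]$ does not depend on $s$ or $F$.

Put $\epsilon=\epsilon_1+\rho^M$. Integrating against $F\,dQ_s$ and using (15) gives
$$\big|Q_{s+N+u}[FG]-a\,Q_{s+N}[F]\big|\le C\epsilon\,Q_s[f].$$
The case $s=0$, $F=1$ determines $a$ up to $C\epsilon$. Hence
$$\big|Q_{s+N+u}[FG]-\chi_N^{-1}Q_{s+N}[F]\,Q_{N+u}[G]\big|\le C\epsilon\,Q_s[f].\tag{17}$$
This bound is trivial when $\epsilon_1>1$.

Take $F=G=1$. The bounded function $z(s)=\log(\chi_{N+s}/\chi_N)$ satisfies $|z(2s)-2z(s)|\le C\epsilon$, and so $\sup|z|\le C\epsilon$. We can make $\epsilon$ arbitrarily small by choosing $M$ and then $k$. Therefore $\chi_t$ converges, and $|\chi_N-A|\le C\epsilon$.

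Taking $G=1$ in (17) now gives $|Q_t[F]-Q_{s+N}[F]|\le C\epsilon Q_s[f]$ for $t\ge s+N$. Taking $F=1$ gives $|Q_t[G]-Q_{N+u}[G]|\le C\epsilon$ for $t\ge N+u$. So $\alpha$ and $\beta$ exist, and (14) holds for $N=Mk$ with $C\epsilon$ in place of $\epsilon(N)$.

A longer gap is handled by viewing $G$ as a function of a longer block. We may thus take $\epsilon(N)=C\min_{Mk\le N}(MB^Mr_k+\rho^M)$ for $N\ge1$. For the last claim, use $r_k\le Ck^{-1/4}$ and take $M$ to be a small multiple of $\log N$. $\square$

The next lemma does not assume (5).

LEMMA 3.4. *Let $d\ge5$ and $\sup_t\chi_t<\infty$. Suppose that $\sum_x\tau_j(x)\delta_{x/\sigma_j}$ converges weakly to a multiple of the standard Gaussian law, where $\sigma_{Kj}/\sigma_j\to\sqrt K$ for each integer $K\ge1$. Then $q_t\le C(1+t)^{-9/4}$.*

PROOF. Let $R=\sigma_j\log K$. By (7), $q_{Kj}\le Cq_j$ and
$$\tau_{(K+1)j}(x)\le q_j\sum_{|z|\le R}\tau_{Kj}(x-z)+q_{Kj}\sum_{|z|>R}\tau_j(z).$$
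Weak convergence to a Gaussian law is uniform over cubes. Hence
$$\limsup_{j\to\infty}\frac{q_{(K+1)j}}{q_j}\le CK^{-d/2}(\log K)^d+Ce^{-c(\log K)^2}.$$
Since $d\ge5$, the right side is less than $(K+1)^{-9/4}$ for a large fixed $K$. Iterate along a geometric sequence, and use (7) for the intermediate times. $\square$

LEMMA 3.5. *Part 1 of Theorem 2.4 holds.*

PROOF. Let $\Delta_j=\gamma_{j+1}-\gamma_j$. Let $H$, with $|H|\le1$, be a function of a window of consecutive increments, preceded by time $s$ and followed by time $u$. By (14), its $Q$-integral changes by at most $C\epsilon(N)$ as $s$ and $u$ vary in $[N,\infty)$. Letting $s,u\to\infty$ and dividing by $A$ defines a stationary law $\nu$ for $(\Delta_j)_{j\in\mathbb Z}$.

By (10), the increments have uniformly bounded moments of order $2+\eta$ under $Q_t$, and hence under $\nu$. Set $\Sigma_j=\Delta_0+\dots+\Delta_{j-1}$. After time $N$ is discarded at each end, the laws of the increments under $Q_t/\chi_t$ and $\nu$ are within $C\epsilon(N)$ in total variation. Consequently, whenever $a_t\to\infty$, the bounded-Lipschitz distance between the laws of $\gamma_t/a_t$ and $\Sigma_{\lfloor t\rfloor}/a_t$ tends to zero.

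Let $F$ and $G$ be indicators of events in two windows, with the window of $G$ starting time $N$ after that of $F$ ends. Lemmas 3.1 and 3.2 give $Q_s[F]\le\alpha(F)/c_1$. Apply (14) with $f=F$ and let the outer lengths tend to infinity. This gives
$$|\nu(FG)-\nu(F)\nu(G)|\le C\epsilon(N)\,\nu(F),$$
so $\nu$ is $\varphi$-mixing with coefficients $O(\epsilon(N))$. The ergodic theorem and the symmetry of $\tau_t$ show that $\Delta_0$ has mean zero.

We use two classical facts about a real, centered, stationary $\varphi$-mixing sequence with a moment of order $2+\eta$. Let $s_j^2$ be the variance of its $j$th partial sum.

(i) Either $s_j$ is bounded, or $s_j\to\infty$. In the second case $s_j^2/j$ is slowly varying, and the partial sums divided by $s_j$ are asymptotically standard normal ([20], Chapter 18).

(ii) If $s_j\to\infty$ and $\sum_i\varphi(2^i)^{1/2}<\infty$, then $s_j^2/j$ has a finite positive limit. This follows from [7], since correlations are bounded by $2\varphi^{1/2}$ ([20], Chapter 17).

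Let $\sigma_j^2$ be the variance of the first coordinate of $\Sigma_j$. If $\sigma_j$ were bounded, symmetry would make the measures $\tau_j$ tight. This contradicts $q_j\to0$ and $\chi_j\ge1$. So the second case of (i) applies, and by symmetry the laws of $\gamma_j/\sigma_j$ are tight.

Applying (i) in every direction shows that all one-dimensional projections of a limit point are centered normal. The limit point is thus Gaussian, and it is standard by symmetry and the choice of $\sigma_j$. Lemma 3.4 now gives $q_t\le C(1+t)^{-9/4}$. Hence $\epsilon(N)\le CN^{-c}$, and (ii) gives $\sigma_j^2/j\to v\in(0,\infty)$. $\square$

PROOF OF THEOREM 2.4. It remains to prove part 2. Let $J_s(U)$ be the indicator that no open path from $U\times\{0\}$ meets $\gamma$ by time $s$. By (9),
$$\nabla_yh_t^\phi(U)=Q_t[J_t(U-y)\,\phi^n(y+\gamma_t)].$$
For an integer $1\le\ell\le t$, (11), the Harris inequality and Lemma 3.2 give
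$$0\le Q_t[J_\ell(U)-J_t(U)]\le C|U|\sum_{j\ge\ell}q_j\le C|U|\ell^{-5/4}.\tag{18}$$
So $g(U)=\lim_tQ_t[J_t(U)]$ exists and is within $C|U|\ell^{-5/4}$ of $\alpha(J_\ell(U))$. It is decreasing, and $g(\varnothing)=A$.

Take $\ell=\lfloor m/3\rfloor$, so that $\ell^{-5/4}\le Cn^{-9/8}$. Replace $J_t$ by $J_\ell$, using (18). Then replace $\phi^n(y+\gamma_t)$ by $G=\phi^n(y+\gamma_t-\gamma_{2\ell})$. The second change costs at most $BQ_{2\ell}[2\wedge(|\gamma_{2\ell}|/\sqrt{vn})]$, which is $o(1)$ by part 1. By (14),
$$Q_t[J_\ell G]=A^{-1}\alpha(J_\ell)\beta(G)+o(1),\qquad\beta(G)=Q_t[G]+o(1).$$
By part 1, $Q_t[G]=A(P_{t/n}\phi)^n(y)+o(1)$. All the $o(1)$ terms are uniform in $t,\phi,y$ and $U$, and (6) follows. $\square$

**4. Applications of Theorem 2.4.** We assume $d\ge5$ and (5) until the final proof. Lemmas 4.1–4.3 compare $X^n$ with martingales and bound its modulus of continuity. Lemma 4.4 identifies the branching rate, and Lemmas 4.5 and 4.6 prove (3) and (4).

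All unscaled times in Lemmas 4.1–4.5 are at most $Tn$. For $\phi\in\mathcal L$, let
$$M^{u,\phi}_s=\mathbb E[\xi_u(\phi^n)\mid\mathcal F_s],$$
where $(\mathcal F_s)$ is the natural filtration. For $s\le u$ this equals $h^\phi_{u-s}(\xi_s)$. We write
$$\|Y\|_p=\big(n\,\mathbb E|Y/n|^p\big)^{1/p},\qquad e_n(U)=\delta_n|U|+n^{-9/8}|U|^2,$$
where the null sequence $\delta_n$ may be enlarged as needed.

LEMMA 4.1. *For $p\ge1$ we have $\mathbb E|\xi_t|^p\le C(1+t)^{p-1}$, and hence $\sup_s\|e_n(\xi_s)\|_p\to0$. For $p\ge2$ and $s'\ge s+1$,*
$$\Big\|\sup_{s\le r\le s'}|M_r^{u,\phi}-M_s^{u,\phi}|\Big\|_p\le C\Big(\frac{s'-s}{n}\Big)^{1/2}.$$

PROOF. Note that $|\nabla_yh^\phi_t|\le\chi_t\le B$. In the contact process, $M$ is therefore a compensated jump martingale whose jumps have size at most $B$ and occur at rate at most $(1+\lambda)|\xi_s|$. In oriented percolation, reveal the bonds leaving the occupied sites one site at a time. Each martingale difference is then at most $B(K+\lambda)$ in absolute value, where $K$ is the number of open bonds just revealed. This number is independent of the past and has all moments.

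In both cases the Burkholder–Rosenthal inequality ([8], or its continuous-time form) gives, for $p\ge2$,
$$\mathbb E\sup_{s\le r\le s'}|M_r-M_s|^p\le C\,\mathbb E\Big[\Big(\int_s^{s'}|\xi_r|\,dr\Big)^{p/2}+\int_s^{s'}|\xi_r|\,dr\Big].\tag{19}$$
Since $M^{t,1}_t=|\xi_t|$, induction over $p=1,2,4,\dots$ proves the moment bound for these $p$, and interpolation gives the others. The right side of (19) is then at most $C(s'-s)^{p/2}n^{p/2-1}$. $\square$

Let $\mathbb G=\mathbb Z_+$ for oriented percolation and $\mathbb G=n^{-1}\mathbb Z_+$ for the contact process.

LEMMA 4.2. *For $s\le u$, let $\mathcal R_s=M^{u,\phi}_s-\xi_s((P_{(u-s)/n}\phi)^n)$. Uniformly in $u$ and $\phi\in\mathcal L$, we have $\sup_s\|\mathcal R_s\|_p\to0$ for each $p\ge2$, and*
$$\Big\|\max_{s\in\mathbb G,\,s\le u}|\mathcal R_s|\Big\|_{100}\to0,\qquad\Big\|\max_{s\in\mathbb G,\,s\le u}|\xi_s|\Big\|_{100}\le C.$$

PROOF. Let $\psi=P_{(u-s)/n}\phi\in\mathcal L$. For $s\ge m$,
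$$\mathcal R_s=\big(M^{u,\phi}_s-M^{u,\phi}_{s-m}\big)+\big(h^\phi_{u-s+m}-h^\psi_m\big)(\xi_{s-m})-\big(M^{s,\psi}_s-M^{s,\psi}_{s-m}\big).$$
In the middle term, add the points of $\xi_{s-m}$ one at a time and apply (6). The main terms cancel because $P_{m/n}\psi=P_{(u-s+m)/n}\phi$. What remains is at most $Ce_n(\xi_{s-m})$, whatever the shape of $\xi_{s-m}$. For $s<m$ we simply use $|\mathcal R_s|\le C|\xi_s|$. By Lemma 4.1, in both cases
$$|\mathcal R_s|\le Z_s+C\delta_n|\xi_{(s-m)^+}|,\qquad\text{where }\|Z_s\|_p\le Cn^{-1/20}\text{ for }p\ge2.\tag{20}$$
This proves the first claim.

There are $O(n^2)$ grid points, so $\|\max_sZ_s\|_{100}\le Cn^{2/100-1/20}\to0$. For $\phi=1$, (20) gives
$$(1-C\delta_n)\max_s|\xi_s|\le\max_sM_s^{u,1}+\max_sZ_s,$$
where the maxima are over the grid. With Lemma 4.1 this proves the last claim. Substituting it into (20) proves the second. $\square$

LEMMA 4.3. *Let $C_2=\sqrt v$. For $\phi\in\mathcal L$ and $T,\varepsilon>0$,*
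$$\lim_{a\downarrow0}\limsup_{n\to\infty}\mu_n\Big(\sup_{s,t\le T,\ |s-t|\le a}|X_t(\phi)-X_s(\phi)|>\varepsilon\Big)=0.$$

PROOF. Let $u_j=j\lceil an\rceil$ and $p=100$. On $[u_{j-1},u_j]$, compare $\xi_s(\phi^n)$ with $M_s^{u_j,\phi}$. Since $\|P_r\phi-\phi\|_\infty\le\sqrt{dr}$, they differ by at most $|\mathcal R_s|+C\sqrt a\,|\xi_s|$ for large $n$.

Let $O_j$ be the oscillation of $\xi_s(\phi^n)$ over the grid points of this interval. There are $O(1/a)$ intervals, so Lemmas 4.1 and 4.2 give
$$\limsup_n\big\|\max_jO_j\big\|_p\le Ca^{1/2-1/p}+C\sqrt a.$$
For oriented percolation, Markov's inequality finishes the proof.

For the contact process, we must also count the jumps between consecutive grid points. The compensator of such a count is at most $(1+\lambda)\int_s^{s+1/n}|\xi_r|\,dr$, and (19) applies to the compensated count. By Lemma 4.1 the count has bounded $p$th moment. The largest of the $O(n^2)$ counts therefore has $\|\cdot\|_p^p\le Cn^{3-p}\to0$. $\square$

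We turn to the covariation of two of the martingales. For $s<u\wedge u'$, the predictable covariation of $M^{u,\phi}$ and $M^{u',\phi'}$ has density (one-step increment, in discrete time)
$$\Gamma_s=\sum_{x\in U}\sum_yK(y-x)\,\mathbb E\big[\nabla_yH(U_{x,y})\,\nabla_yH'(U'_{x,y})\big]\Big|_{U=\xi_s},\tag{21}$$
with the following notation.

For the contact process, $H=h^\phi_{u-s}$, $H'=h^{\phi'}_{u'-s}$ and $K=\delta_0+\lambda D$. Both $U_{x,y}$ and $U'_{x,y}$ equal $U\setminus\{x\}$ if $y=x$, and $U$ otherwise. Then (21) is the usual sum over jumps.

For oriented percolation, $H=h^\phi_{u-s-1}$, $H'=h^{\phi'}_{u'-s-1}$ and $K=\lambda D(1-\lambda D)$. Order the bonds of one time step lexicographically by starting point, and then by the enumeration of their steps. Let $U_{x,y}$ and $U'_{x,y}$ be the values of $\xi^U_1$ in two configurations in which the bond from $x$ to $y$ is closed, the earlier bonds agree, and the later bonds are independent. Then (21) follows by revealing the bonds in order and summing the covariances of the martingale differences.

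For finite $U\ni0$, define
$$V(U)=\sum_yK(y)\,\mathbb E\big[g(U_{0,y}-y)\,g(U'_{0,y}-y)\big].$$
This function is bounded and decreasing, and $V(\{0\})>0$ because $g(\varnothing)>0$. Suppose that $u\wedge u'-s\ge m+1$, and put $\psi=(P_{(u-s)/n}\phi)(P_{(u'-s)/n}\phi')$. Since $\sum_yK(y)|y|<\infty$ and $\mathbb E|U_{x,y}|\le C|U|$, (6) gives
$$\Big|\Gamma_s-\sum_{x\in\xi_s}\psi^n(x)V(\xi_s-x)\Big|\le Ce_n(\xi_s).\tag{22}$$

LEMMA 4.4. *There is a constant $\kappa\in(0,\infty)$ such that, for all $\phi\in\mathcal L$ and finite $U$,*
$$\Big|\mathbb E\sum_{y\in\xi^U_m}\phi^n(y)\big(V(\xi^U_m-y)-\kappa\big)\Big|\le Ce_n(U).$$

PROOF. We first bound the effect of one extra point on $V$. The definition of $g$ gives $0\le g(U)-g(U\cup\{z\})\le A-g(\{z\})$. By (11), the Harris inequality, Lemma 3.2 and Fatou's lemma,
$$\sum_z\tau_t(z-x)\big(A-g(\{z\})\big)\le C\sum_{j\ge0}\|\tau_t*\tau_j\|_\infty\le C\sum_{j\ge0}\min(q_t,q_j)\le C(1+t)^{-5/4}.$$
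Adding $z\ne0$ to $U$ adds to each of $U_{0,y}$ and $U'_{0,y}$ either $z$ or the offspring of $z$. Convolving $A-g(\{\cdot\})$ with $K$, and also with $\lambda D$ for oriented percolation, we thus obtain a function $R\ge0$ such that
$$V(U)-V(U\cup\{z\})\le R(z),\qquad\sup_x\sum_z\tau_t(z-x)R(z)\le C(1+t)^{-5/4}.\tag{23}$$

Consider a block of integer length $t\ge L\ge1$ and a finite set $U\ni0$. Put $V^U=V(\xi_t^U-\gamma_t)$ and $V_L=V(\zeta_L-\gamma_t)$, where $\zeta_L$ is the set of sites reached at time $t$ from $(\gamma_{t-L},t-L)$. Then $V_L$ is a function of the final block of length $L$, and it decreases with $L$. Define
$$\kappa=A^{-1}\lim_{L\to\infty}\beta(V_L).$$

Every $z\in\xi^U_t\setminus\zeta_L$ is the endpoint of an open path of one of two kinds. The path either starts in $U\times\{0\}$ and avoids $\gamma$, or leaves $\gamma$ before time $t-L$ and never returns. Let $Y$ be the sum of $R(z-\gamma_t)$ over all endpoints $z$ of such paths. Then $Y$ is increasing in $\omega$, and $0\le V_L-V^U\le Y$.

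The expected number of ways to leave $\gamma$ during the $j$th unit interval is at most $CN_j$. This counts open bonds, arrows, and the sites that $\gamma$ vacates when it jumps. So (23), followed by the Harris inequality and Lemma 3.2, gives
$$\mathbb E^\gamma Y\le C|U|t^{-5/4}+C\sum_{j<t-L}N_j\,(t-j)^{-5/4},\qquad Q_t[Y]\le C|U|t^{-5/4}+CL^{-1/4}.\tag{24}$$

Now let $U$ be any finite set, and order it. Attribute each $y\in\xi^U_m$ to the first $x\in U$ connected to it. By (9), the expectation in the lemma equals
$$\sum_{x\in U}Q_m\big[J_m(U_{<x}-x)\,\phi^n(x+\gamma_m)\,(V^{U-x}-\kappa)\big],$$
where $U_{<x}$ is the set of points preceding $x$. With $\ell=\lfloor m/3\rfloor$, replace $J_m$ by $J_\ell$, $\phi^n(x+\gamma_m)$ by $\phi^n(x)$, and $V^{U-x}$ by $V_\ell$. By (18), Lemma 3.5 and (24), each summand changes by at most $o(1)+Cn^{-9/8}|U|$. By (14), the new summand is
$$A^{-1}\phi^n(x)\,\alpha(J_\ell(U_{<x}-x))\,\big(\beta(V_\ell)-A\kappa\big)+o(1)=o(1),$$
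uniformly in $x$, $U$ and $\phi$. This proves the stated bound.

It remains to show that $\kappa>0$. Fix a path $\sigma$ of length $L$ with $\pi_L(\{\sigma\})>0$, taking the constant path for the contact process. Then $w(\sigma)\ge e^{-C_0r_0}$. Let $\mathcal E$ be the event that no open bond or arrow, other than its own, leaves $\sigma$. This event is decreasing and has positive probability.

Restrict $Q_t$ to blocks that end with $\sigma$ and on which $\mathcal E$ occurs, and take $U=\{0\}$. The final block then has no bypass, and $V_L=V(\{0\})$. So $IV^{\{0\}}\ge IV(\{0\})-Y$, where $I$ refers to the junction at time $t-L$. The Harris inequality, (13) and (24) give
$$Q_t[V^{\{0\}}]\ge\pi_L(\{\sigma\})\,\mathbb P^\sigma(\mathcal E)\,\big(e^{-C_0r_0}V(\{0\})-CL^{-1/4}\big).$$
For a large fixed $L$, the right side is positive and does not depend on $t$. Since $V_{L'}\ge V^{\{0\}}$ for every $L'\le t$, we conclude that $\kappa>0$. $\square$

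From now on we take $C_1=1/\kappa$, $C_2=\sqrt v$ and $C_3=\kappa/A$.

LEMMA 4.5. *Condition* (3) *holds for every $r\ge2$.*

PROOF. By linearity it suffices to prove convergence of $E_{\mu_n}[\prod_{i=1}^lX_{t_i}(\phi_i)]$ for $\phi_i\in\mathcal L$ and $t_i>0$. The case $l=1$ is part 1 of Theorem 2.4. For $l\ge2$, put $\psi_t^{ij}=(P_{t_i-t}\phi_i)(P_{t_j-t}\phi_j)$. The canonical measure satisfies
$$E_{\mathbb N_0}\Big[\prod_iX_{t_i}(\phi_i)\Big]=\sum_{i<j}\int_0^{t_i\wedge t_j}E_{\mathbb N_0}\Big[X_t(\psi^{ij}_t)\prod_{k\ne i,j}X_{t\wedge t_k}(P_{(t_k-t)^+}\phi_k)\Big]\,dt.\tag{25}$$
To see this, recall that $X$ evolves as super-Brownian motion after any time $\varepsilon>0$. Apply Itô's formula from time $\varepsilon$ to the product of the martingales $X_{t\wedge t_i}(P_{(t_i-t)^+}\phi_i)$. The initial term is $O(\varepsilon^{l-1})$ by (2).

We show that (25) holds for $\mu_n$ up to $o(1)$. The integrands are bounded by Lemma 4.1, so induction on $l$ and dominated convergence will then finish the proof.

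Let $u_i=nt_i$ and $M^i=M^{u_i,\phi_i}$. Expand the increments of $\prod_iM^i_s$, using Itô's formula for the contact process. Terms with one increment have mean zero. A product of $j\ge3$ increments contributes at most $C|\xi_s|^{j/2}$ per unit time, given $\mathcal F_s$. This follows from the conditional form of (19) for oriented percolation, and from the bounds on jump sizes and rates for the contact process. By Hölder's inequality and Lemma 4.1, such terms contribute $O(n^{l-j/2})$ in total. Hence
$$\mathbb E\prod_iM^i_{u_i}=\sum_{i<j}\int_0^{u_i\wedge u_j}\mathbb E[\Pi^{ij}_s\,\Gamma^{ij}_s]\,ds+O(n^{l-3/2}),\qquad\Pi^{ij}_s=\prod_{k\ne i,j}M^k_s,\tag{26}$$
where $\Gamma^{ij}$ is given by (21) for the pair $M^i,M^j$. Since $|\Gamma_s^{ij}|\le C|\xi_s|$, the integrand is $O(n^{l-2})$, uniformly in $s$.

Fix $0<t<t_i\wedge t_j$, let $s=nt$, and drop the superscripts $ij$. By Hölder's inequality, each of the following successive changes alters the integrand by $o(n^{l-2})$.

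1. Replace $\Gamma_s$ by $\sum_{x\in\xi_s}\psi_t^n(x)V(\xi_s-x)$, using (22).
2. Replace $\Pi_s$ by $\Pi_{s-m}$, using Lemma 4.1.
3. Replace $V$ by $\kappa$, using the Markov property at time $s-m$ and Lemma 4.4 for $\psi_t/2\in\mathcal L$.
4. Replace $\Pi_{s-m}$ by $\Pi_s$ again.
5. Replace each $M^k_s$ by $\xi_{s\wedge u_k}((P_{(t_k-t)^+}\phi_k)^n)$, using Lemma 4.2.

Multiply (26) by $C_3C_1^ln^{1-l}$. Since $C_1\kappa=1$, dominated convergence gives (25) for $\mu_n$, up to $o(1)$. $\square$

The next argument is a variant of one in [13]. A truncated first moment takes the place of the cluster tail bound used there.

LEMMA 4.6. *Condition* (4) *holds.*

PROOF. Let $\theta(t)=\mathbb P(\xi_t\ne\varnothing)$ and $a>0$. By the Markov property and a union bound,
$$\theta(n+t)\le\mathbb P(X^n_1(1)>a)+\theta(t)\,\mathbb E[\,|\xi_n|\,;X^n_1(1)\le a].$$
Lemma 4.5, Proposition 2.3 of [18] and (2) turn this into
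$$\theta(n+t)\le\frac{2+o(1)}{C_3n}+\big(2Aa^2+o(1)\big)\theta(t),\tag{27}$$
uniformly in $t$.

With $t=n$ and $a$ small, (27) gives $\theta(2n)\le C/n+\theta(n)/4$ for large $n$. So $2^j\theta(2^j)$ is bounded, and $\theta(t)\le C/t$. Next take $t=\lfloor\varepsilon n\rfloor$ in (27) to get
$$\limsup_nC_3n\,\theta(n+\lfloor\varepsilon n\rfloor)\le2+Ca^2/\varepsilon.$$
Let $a\downarrow0$ and then $\varepsilon\downarrow0$. Since $\theta$ is monotone, $\limsup_tC_3t\,\theta(t)\le2$. On the other hand, $C_3n\,\theta(n)\ge\mu_n(X_1(1)>a)\to2e^{-2a}$ for every $a>0$. Thus $C_3t\,\theta(t)\to2$, which gives (4). $\square$

PROOF OF THEOREM 2.2. Assume (a). Lemmas 4.5 and 4.6 give (3) and (4). By Proposition 2.4 of [18], the finite-dimensional distributions of $\mu_n(\cdot\,,S>\varepsilon)$ converge to those of $\mathbb N_0(\cdot\,,S>\varepsilon)$.

Choose a countable convergence-determining family $\{\phi_i\}\subset\mathcal L$ containing 1, and metrize $M_F(\mathbb R^d)$ by $\sum_i2^{-i}(1\wedge|X(\phi_i)-X'(\phi_i)|)$. For fixed $a>0$, the laws of the step paths $t\mapsto X_{a\lfloor t/a\rfloor}$ converge weakly on $\mathcal D$, because the finite-dimensional distributions converge. By Lemma 4.3, these step paths approximate $X$ locally uniformly in $\mu_n$-measure, as $n\to\infty$ and then $a\downarrow0$. They also approximate $X$ under $\mathbb N_0$, by continuity of paths. After the measures are normalized, the standard approximation theorem ([5], Theorem 3.2) gives weak convergence on $\mathcal D$. This proves (c).

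Clearly (c) implies (b). Finally, assume (b). Taking $t_1=1$ in (3) gives
$$C_1C_3\sum_x\tau_n(x)e^{ik\cdot x/(C_2\sqrt n)}\to e^{-|k|^2/2}.$$
The case $k=0$ and (7) show that $\chi_t$ is bounded. By Lévy's continuity theorem, Lemma 3.4 applies with $\sigma_j=C_2\sqrt j$. The triangle is therefore at most
$$\int_0^\infty\!\!\int_0^\infty\chi_s\chi_t\,q_{s+t}\,ds\,dt\le C\int_0^\infty(1+t)^{-5/4}\,dt<\infty,$$
and (a) holds. $\square$
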